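\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,mathtools,amsthm}
\usepackage{shuffle}
\usepackage{cleveref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\bk}{{\boldsymbol{k}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\XY}{\langle\!\langle X,Y\rangle\!\rangle}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\per}{per}
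\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Hol}{Hol}

\title[Holomorphic Hyperlogarithms and $2$-adic Multiple Zeta Values]
{Some Remarks on Holomorphic Hyperlogarithms and the $2$-adic Multiple Zeta Values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The multiple polylogarithms converge $2$-adically at the point $2$, but their values there
are in general of level two. We construct an algebra of hyperlogarithms based at $2$ which are
holomorphic on the $2$-adic unit disc, and whose values at $0$ are exactly the rational linear
combinations of the $2$-adic multiple zeta values. We determine its dimension in every weight;
it is asymptotically two fifths of the dimension of all hyperlogarithms.
As an application, we prove that the $2$-adic multiple zeta values of weight $k\ge 8$ span a space
of dimension at least $2^{k/3}/(51k^{5/3})$.
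\end{abstract}

\maketitle

\section{Introduction}
Let $\bk=(k_1,\ldots,k_r)$ be an index, that is, a tuple of positive integers.
The multiple harmonic sums and their generating series, the multiple polylogarithm, are
\[\zeta_{<N}(\bk)\coloneqq\sum_{0<m_1<\cdots<m_r<N}\frac{1}{m_1^{k_1}\cdots m_r^{k_r}},\qquad
\Li_\bk(t)\coloneqq\sum_{N=1}^\infty\zeta_{<N}(k_1,\ldots,k_{r-1})\frac{t^N}{N^{k_r}}.\]
For $k_r\ge 2$, the real number $\Li_\bk(1)$ is the multiple zeta value.
The central problem on these numbers is to find the dimension of the space they span in each weight.

The upper bound in this problem is now well understood in terms of finite sums.
The formula of Maesaka--Seki--Watanabe \cite{MSW}, which Yamamoto \cite{Y} extended to star and Schur sums,
led to the Fibonacci bound of \cite{HMSW}, and Seki \cite{Se} has derived the conjecturally sharp bound
from finite sums by the method of Hirose \cite{H}.
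The other half of the problem is to show that there are no further relations.
This article concerns that half, for the $2$-adic multiple zeta values.

Furusho \cite{F1} defined the $p$-adic multiple zeta value $\zeta_p(\bk)\in\Q_p$
as the limit at $t=1$ of Coleman's continuation of $\Li_\bk(t)$.
Let $\cZ_k\subset\Q_2$ be the $\Q$-span of the $\zeta_2(\bk)$ of weight $k$, with $\cZ_0=\Q$.
If we put
\begin{equation}\label{eq:a_k}
\sum_{k\ge 0}a_ks^k\coloneqq\frac{1-s^2}{1-s^2-s^3},
\end{equation}
then $\dim_\Q\cZ_k\le a_k$, and equality is conjectured \cite{Ya}.
The number $a_k$ grows like $(1.3247\ldots)^k$.
The results in the opposite direction by Calegari \cite{C} and Sprang \cite{Sp} concern depth one.

The definition gives no convergent series or integral for $\zeta_2(\bk)$, since $t=1$ lies outside
the disc of convergence. The point $t=2$ lies inside it, and in weight three one has, in $\Q_2$,
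\begin{equation}\label{eq:example}
\sum_{N=1}^\infty\frac{2^N}{N^3}=\frac78\zeta_2(3),\qquad
\sum_{N=1}^\infty\zeta_{<N}(1)\frac{2^N}{N^2}=\frac74\zeta_2(3).
\end{equation}
In higher weight, however, the values $\Li_\bk(2)$ are periods of level two, like the alternating
multiple zeta values. Our first result extends \eqref{eq:example} to all weights,
at the level of functions.

Let $\fh=\Q\langle x,y\rangle$, graded by the length (or weight) of words and equipped with
the shuffle product $\shuffle$. For $f\in\fh$ we write
\[f=\varepsilon(f)+(\partial_0f)x+(\partial_1f)y,\qquad\varepsilon(f)\in\Q.\]
The maps $\partial_0,\partial_1$ are derivations for $\shuffle$.
Let $\cO\subset\Q_2[[t]]$ be the ring of series convergent for $|t|_2<1$, and choose the branch of
the logarithm with $\log 2=0$. The \emph{hyperlogarithm} $L_f\in\cO[\log t]$ based at $2$ is defined by
\[\frac{dL_f}{dt}=\frac{L_{\partial_0f}}{t}+\frac{L_{\partial_1f}}{t-1},\qquad L_f(2)=\varepsilon(f).\]
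It satisfies $L_{f\shuffle g}=L_fL_g$. We call $L_f$ \emph{holomorphic} if it belongs to $\cO$.

\begin{thm}\label{thm:algebra}
There is a graded subalgebra $\cF=\bigoplus_k\cF_k$ of $(\fh,\shuffle)$ with the following properties.
\begin{enumerate}
\item Its Hilbert series is
\[\sum_{k\ge 0}(\dim_\Q\cF_k)s^k=\frac{1-s-s^2}{(1-2s)(1-s^2-s^3)}
=1+s+2s^2+4s^3+7s^4+14s^5+27s^6+\cdots.\]
In particular, $2^{-k}\dim_\Q\cF_k$ decreases to $2/5$.
\item If $f\in\cF$, then $\partial_0f$, $\partial_1f$ and $fy$ belong to $\cF$.
\item $L_f$ is holomorphic for every $f\in\cF$, and
\[\{L_f(0)\mid f\in\cF_k\}=\cZ_k\qquad(k\ge 0).\]
\end{enumerate}
\end{enumerate*}
\end{thm}

Families of level two \emph{values} which descend to level one were found by Glanois \cite{G} and
Murakami \cite{M}. What matters here is that the \emph{functions} $L_f$ can be multiplied, differentiated
and integrated without leaving level one, and that there are almost as many of them as there are words.
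This allows us to prove the following.

\begin{thm}\label{thm:bound}
For every $k\ge 8$, we have
\[\dim_\Q\cZ_k\ge\frac{2^{k/3}}{51\,k^{5/3}}.\]
\end{thm}

Since $2^{1/3}=1.2599\ldots$, this falls short of the conjectured rate $1.3247\ldots$.
The construction is also special to the prime $2$.

The article is organized as follows.
In \S2, we define $\cF$ by means of the motivic Galois group of $\Z[1/2]$ and prove (1) and (2) of
\Cref{thm:algebra}. The key observation is that the ramification at $2$ acts on paths from $2$ to $0$
through the loop around $0$. In \S3, we pass to $2$-adic periods and prove (3).

In \S4, we study the integrals $\int_2^0t^iL_fL_g\,dt$ and prove a non-vanishing result for the matrices
formed from them. In \S5, we estimate a determinant of this kind and deduce \Cref{thm:bound},
together with a version over number fields.

Finally, in \S6, we restate the dimension conjecture as a property of holomorphic hyperlogarithms.

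\subsection*{Notation}
We put $\cF_{\le k}=\bigoplus_{j\le k}\cF_j$ and $\cZ_{\le k}=\sum_{j\le k}\cZ_j\subset\Q_2$.
The completed algebra $\Q\XY$ is dual to $\fh$, the words in $X,Y$ being dual to the words in $x,y$;
the pairing is written $\langle\ ,\ \rangle$.
The dual of a vector space $A$ is denoted by $A^*$.

\section{Unramified hyperlogarithms}

We first recall the results on mixed Tate motives that we need.
Let $U$ and $\overline{U}$ be the prounipotent radicals of the de Rham motivic Galois groups of
mixed Tate motives over $\Z[1/2]$ and over $\Z$. Let $\fu$ and $\overline{\fu}$ be their graded Lie algebras,
and let $\cA$ be the graded affine ring of $\overline{U}$.
On $\mathbb{P}^1\setminus\{0,1,\infty\}$ we use the base points $2$, $-1$ and the standard tangential base points
$\vec0$, $\vec1$. The scheme $\Pi_{a,b}$ of de Rham paths from $a$ to $b$ is identified with the scheme of
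group-like series in $X,Y$. Its affine ring is $\fh$, with $x$ and $y$ standing for $dt/t$ and $dt/(t-1)$,
and the composition $\Pi_{a,b}\times\Pi_{b,c}\to\Pi_{a,c}$ is the product of series.

\begin{enumerate}
\item[(a)] (Deligne--Goncharov \cite{DG})
$\fu$ is free on one generator in each degree $1,3,5,\ldots$, and its quotient $\overline{\fu}$ is free on
one generator in each degree $3,5,\ldots$. Thus $\dim\cA_k=a_k$.
The group $U$ acts on all $\Pi_{a,b}$, compatibly with composition and with the automorphisms of the curve.
If $a,b\in\{\vec0,\vec1\}$, it acts through $\overline{U}$. On $\Pi_{\vec0,\vec0}$ it fixes $X$.
\item[(b)] (Brown \cite{B})
The coefficients of degree $k$ of $u(1)\in\Pi_{\vec0,\vec1}$, as functions of $u$, span $\cA_k$.
\item[(c)] (Deligne \cite{D}; see also \cite[\S4.4.1]{G})
The coefficients of $u(1)\in\Pi_{\vec0,-1}$ span the affine ring of $U$.
Indeed, the motivic values $\Li_\bk(-1)$ with all $k_i$ odd form a basis of it.
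\end{enumerate}

Let $\sigma$ be a generator of $\fu$ of degree one, and let $\fk$ be the kernel of $\fu\to\overline{\fu}$.
By (a), $\fu/(\sigma)$ surjects onto $\overline{\fu}$ and has the same Hilbert series.
Hence $\fk$ is the ideal generated by $\sigma$.

From now on, $u(h)$ denotes the action of $u\in U$ on $\Pi_{2,\vec0}$, extended linearly to all series $h$,
and $u_0(h)$ denotes its action on $\Pi_{\vec0,\vec0}$. Then $u_0$ is an algebra automorphism, and
\begin{equation}\label{eq:action}
u(h)=u(1)\,u_0(h).
\end{equation}
In particular, each $\delta\in\fk$ acts as left multiplication by the Lie polynomial
$\beta(\delta)\coloneqq\delta(1)$, and $\beta$ is a homomorphism of graded Lie algebras on $\fk$.

The coefficients of $X$ and $Y$ in $u(1)$ are the motivic logarithms of $1/2$ and $-1$.
The first is non-zero and the second is zero. We may therefore normalize $\sigma$ so that
\begin{equation}\label{eq:sigma}
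\beta(\sigma)=X.
\end{equation}

\begin{defn}
Let $\cF\subset\fh$ be the ring of $\fk$-invariant functions on $\Pi_{2,\vec0}$, that is,
\[\cF\coloneqq\bigl\{f\in\fh\bigm|\langle f,\beta(\fk)\,\Q\langle X,Y\rangle\rangle=0\bigr\}.\]
For $f\in\fh$, let $\val(f)$ be the function $u\mapsto\langle f,u(1)\rangle$ on $U$.
\end{defn}

Thus $\cF$ is a graded subalgebra of $\fh$, the largest subobject which is unramified at $2$.
We have $\val(\cF_k)\subset\cA_k$.

\begin{lem}\label{lem:criterion}
An element $f\in\fh$ belongs to $\cF$ if and only if
\[\langle f,u(1)Xh\rangle=0\]
for every $\Q$-algebra $R$, every $u\in U(R)$ and every $h\in R\XY$.
\end{lem}
\begin{proof}
Since $\fk$ is the ideal generated by $\sigma$, the space $\cF$ is the largest $U$-submodule of $\fh$
annihilated by $\sigma$. By \eqref{eq:sigma}, $f$ belongs to it if and only if
$\langle f,u(Xh)\rangle=0$ for all $u$ and $h$.
We have $u(Xh)=u(1)Xu_0(h)$ by \eqref{eq:action} and (a), and $u_0$ is bijective.
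\end{proof}

\begin{prop}\label{prop:recursion}
For every $k\ge 0$, we have
\begin{equation}\label{eq:recursion}
\cF_{k+1}=\cF_k\,y\ \oplus\ \{f\in\cF_k\mid\val(f)=0\}\,x.
\end{equation}
\end{prop}
\begin{proof}
Write $h=c+h_0X+h_1Y$ with $c\in R$. Then
\[\langle f,u(1)Xh\rangle
=c\val(\partial_0f)(u)+\langle\partial_0f,u(1)Xh_0\rangle+\langle\partial_1f,u(1)Xh_1\rangle.\]
By \Cref{lem:criterion}, $f\in\cF$ holds if and only if
$\partial_0f\in\cF$, $\partial_1f\in\cF$ and $\val(\partial_0f)=0$.
\end{proof}

\begin{proof}[Proof of \Cref{thm:algebra} (1) and (2)]
Part (2) is contained in \Cref{prop:recursion}.

For (1), we first show that $\beta$ is injective on $\fk$. Suppose $\beta(\delta)=0$.
Then $\delta$ acts trivially on $\Pi_{2,\vec0}$.
Applying $t\mapsto 1-t$ and reversing paths, we see that it acts trivially on $\Pi_{\vec1,-1}$.
It also acts trivially on $\Pi_{\vec0,\vec1}$ by (a), and hence on $\Pi_{\vec0,-1}$.
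Now (c) gives $\delta=0$.

By the Poincar\'e--Birkhoff--Witt theorem, the enveloping algebra of $\fk$ has Hilbert series
\[\frac{1-s^2}{1-s-s^2}\bigg/\frac{1-s^2}{1-s^2-s^3}=\frac{1-s^2-s^3}{1-s-s^2},\]
and $\Q\langle X,Y\rangle$ is a free graded left module over it through $\beta$.
The space $\cF$ is the graded dual of $\Q\langle X,Y\rangle/\beta(\fk)\Q\langle X,Y\rangle$.
Its Hilbert series is therefore $1/(1-2s)$ divided by the above series, as claimed.

Comparing with \eqref{eq:a_k}, we can restate this as
\begin{equation}\label{eq:dim}
\dim\cF_0=1,\qquad\dim\cF_{k+1}=2\dim\cF_k-a_k.
\end{equation}
Hence $2^{-k}\dim\cF_k$ decreases to $1-\sum_ka_k2^{-k-1}=2/5$.
\end{proof}

We record two consequences. First, \eqref{eq:recursion} and \eqref{eq:dim} show that
$\val(\cF_k)$ has dimension $a_k$, so that
\begin{equation}\label{eq:onto}
\val(\cF_k)=\cA_k.
\end{equation}
Second, we have $\frac25\,2^k\le\dim\cF_k\le 2^{k-1}$ for $k\ge 1$, and hence
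\begin{equation}\label{eq:size F}
\frac45\,2^k\le\dim\cF_{\le k}\le 2^k\qquad(k\ge 0).
\end{equation}

\section{The $2$-adic values}

The generating series $\sum_wL_w\,w(X,Y)$, taken over all words $w$, is a solution of
\[\frac{dG}{dt}=G\cdot\Bigl(\frac Xt+\frac Y{t-1}\Bigr).\]
This equation has a unique solution $G_0(t)=e^{X\log t}H(t)$ with $H\in\cO\XY$ and $H(0)=1$.
It is the generating series of the multiple polylogarithms. Thus
\begin{equation}\label{eq:Psi}
L_f(t)=\langle f,\Psi\,e^{X\log t}H(t)\rangle,\qquad\text{where}\quad\Psi\coloneqq G_0(2)^{-1}.
\end{equation}

We use the comparison theorems of $p$-adic Hodge theory in the following form.

\begin{thm}[\cite{O,AIK,V,F2}]\label{thm:comparison}
There exists $u_2\in U(\Q_2)$ which sends $1\in\Pi_{\vec0,\vec1}$ to the $2$-adic Drinfeld associator
and $1\in\Pi_{2,\vec0}$ to $\Psi$.
\end{thm}

Since the point $2$ has bad reduction, we explain how this statement is obtained from the references.
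The $2$-adic realization of a mixed Tate motive is semistable.
With our branch of the logarithm, Fontaine's functor therefore gives a Frobenius automorphism $\varphi$
of the de Rham fibre functor over $\Q_2$ \cite{CU,DN}.
It acts on different weight-graded pieces by different powers of $2$.
So there is a unique $u_2\in U(\Q_2)$ carrying the de Rham grading to the eigenspace grading of $\varphi$,
and $u_2(1)$ is the unique $\varphi$-invariant path in each $\Pi_{a,b}$.

The automorphism $\varphi$ agrees with the log-crystalline Frobenius.
This is due to Olsson \cite{O} for tangential base points, and to Andreatta--Iovita--Kim \cite{AIK} for
$\Pi_{2,2}$, where one uses the semistable model separating $0$ and $2$.
The paths invariant under the log-crystalline Frobenius are those of Coleman integration.
From $\vec0$ to $\vec1$ this path is the associator \cite{F2}, and within the residue disc of $0$
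it is the analytic parallel transport \cite{V,KL}.
Consequently, $u_2(1)$ and $\Psi$ both conjugate $\varphi$ on $\Pi_{\vec0,\vec0}$ into $\varphi$ on $\Pi_{2,2}$.
For $g=u_2(1)^{-1}\Psi$, the element $g^{-1}\varphi(g)$ is then central, hence trivial. This forces $g=1$.

\begin{proof}[Proof of \Cref{thm:algebra} (3)]
Let $\per\colon\cA\to\Q_2$ be the evaluation at $u_2$.
The coefficients of degree $k$ of the $2$-adic associator span $\cZ_k$ \cite{F1},
so $\per(\cA_k)=\cZ_k$ by (b).

Let $f\in\cF$. \Cref{lem:criterion} with $u=u_2$ shows that $\langle f,\Psi Xh\rangle=0$ for all $h$.
Hence the factor $e^{X\log t}$ may be omitted from \eqref{eq:Psi}, and
\[L_f(t)=\langle f,\Psi H(t)\rangle\in\cO,\qquad L_f(0)=\per(\val(f)).\]
The assertion on the values follows from \eqref{eq:onto}.
\end{proof}

\begin{ex}
For $k=1,2,3$, the space $\cF_k$ is spanned by the words beginning with $y$.
We have $L_y=\log(1-t)$, and the identities \eqref{eq:example} read
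\[L_{yxx}(0)=\frac78\zeta_2(3),\qquad L_{yyx}(0)=-\frac74\zeta_2(3).\]
In weight four, neither $yxxx$ nor $yyxx$ belongs to $\cF$, but $2yxxx+yyxx$ does.
\end{ex}

\section{Moments and a non-vanishing result}

In this section and the next, we use only \Cref{thm:algebra} and its consequence \eqref{eq:size F}.

\begin{defn}
For $h\in\cF$ and $i\ge 0$, we set
\[m_i(h)\coloneqq\int_2^0t^iL_h(t)\,dt,\qquad\kappa(h)\coloneqq L_{(\partial_1h)y}(0),\]
where the power series is integrated term by term.
\end{defn}

\begin{lem}\label{lem:moments}
We have
\begin{equation}\label{eq:moments}
-(i+1)\,m_i(h)=2^{i+1}\varepsilon(h)+\kappa(h)+m_i(\partial_0h)+\sum_{l=0}^im_l(\partial_1h).
\end{equation}
In particular, $m_i(h)\in\cZ_{\le k}$ for $h\in\cF_{\le k}$.
\end{lem}
\begin{proof}
Integrate $(t^{i+1}L_h)'$ from $2$ to $0$, and use
$t^{i+1}/(t-1)=1/(t-1)+\sum_{l=0}^it^l$. This gives \eqref{eq:moments}.
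By \Cref{thm:algebra} (2) and (3), $\kappa(h)$ belongs to $\cZ_{\le k}$.
The last assertion follows by induction on the weight.
\end{proof}

Put $\partial_2=0$ and $(\kappa_0,\kappa_1,\kappa_2)=(-\varepsilon-\kappa,\kappa,\varepsilon)$.
In terms of the formal series $M_h(z)=\sum_{i\ge 0}m_i(h)z^{-i-1}$, the relation \eqref{eq:moments} becomes
\begin{equation}\label{eq:ODE}
\frac{dM_h}{dz}=\sum_{a=0}^2\frac{M_{\partial_ah}+\kappa_a(h)}{z-a}.
\end{equation}

Now fix a number field $\K\subset\Q_2$ and integers $0\le j\le k$.
Let $V$ be the $\K$-span of $\cZ_{\le k}$, and set
\begin{gather*}
A=\cF_{\le k-j}\otimes\K,\qquad B=\cF_{\le j}\otimes\K,\qquad C=V^*\otimes_\K B,\\
D=\dim_\K V,\qquad N_A=\dim_\K A,\qquad N_B=\dim_\K B.
\end{gather*}
We define a bilinear pairing $C[z]\times A[z]\to\K$ and a linear map $\pr\colon C\to B$ by
\[\bigl(z^i\,\lambda\otimes g,\ z^lf\bigr)\coloneqq\lambda\bigl(m_{i+l}(g\shuffle f)\bigr),\qquad
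\pr(\lambda\otimes g)\coloneqq\lambda(1)\,g.\]

\begin{prop}\label{prop:nonvanishing}
Suppose that $N_A>DN_B$, and let $n$ be sufficiently large.
If $G\in C[z]$ has degree less than $n$ and is orthogonal to all elements of $A[z]$ of degree less than $n$,
then $\pr(G)=0$.
\end{prop}

The proof combines two classical ideas: differentiating an approximation, as in Shidlovskii's lemma,
and Mahler's duality between the two types of Pad\'e approximation. We need a standard fact.

\begin{lem}\label{lem:constant}
Let $T_0,T_1,T_2$ be simultaneously strictly triangular endomorphisms of a finite-dimensional
$\K$-vector space $W$, and let $\nabla=d/dz+\sum_aT_a/(z-a)$.
Then every $\nabla$-stable $\K(z)$-subspace $\cS$ of $W\otimes\K(z)$ is of the form $S\otimes\K(z)$,
where $S\subset W$ is stable under each $T_a$.
\end{lem}
\begin{proof}
To see that $\cS$ is defined over $\K$, we pass to its top exterior power and assume that $\cS$ is a line.
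Order the coordinates so that each coordinate of $T_av$ depends only on earlier coordinates of $v$.
Choose a generator $v$ of $\cS$ whose first non-zero coordinate is $1$.
The same coordinate of $\nabla v$ is $0$, so $\nabla v=0$.
If $v$ had a pole of order $r\ge 1$ at some point of $\mathbb{P}^1$, then $r$ would be an eigenvalue of the
residue of $\nabla$ there. All residues are nilpotent, so $v$ is constant.
Finally, $T_aS\subset S$ follows by taking the residue of $\nabla v$ at $a$ for $v\in S$.
\end{proof}

\begin{proof}[Proof of \Cref{prop:nonvanishing}]
For $\gamma=\lambda\otimes g\in C$ and $f\in A$, put
\[M(\gamma,f)=\lambda(M_{g\shuffle f})\in z^{-1}\K[[z^{-1}]],\qquad
\kappa_a(\gamma,f)=\lambda(\kappa_a(g\shuffle f)),\]
and extend these $\K[z]$-bilinearly. For $G\in C[z]$, $F\in A[z]$ and $l\ge 0$,
the coefficient of $z^{-l-1}$ in $M(G,F)$ is $(G,z^lF)=(z^lG,F)$.

Let $\partial_a$ act on $C$ through the factor $B$. On $W=C\oplus A^*$, define
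\[T_a(\gamma,\alpha)=\bigl(\partial_a\gamma,\ -\alpha\circ\partial_a-\kappa_a(\gamma,\cdot)\bigr)
\qquad(a=0,1,2).\]
These operators are simultaneously strictly triangular, because $\partial_a$ lowers the weight.
Let $\nabla$ be as in \Cref{lem:constant}.
For $w=(G,Q)\in W[z]$, define the remainder $R_w(f)=M(G,f)-Q(f)$.
Since $\partial_a$ is a derivation, \eqref{eq:ODE} gives
\begin{equation}\label{eq:remainder}
R_{q\nabla w}(f)=q\cdot\biggl(\frac{d}{dz}R_w(f)-\sum_{a=0}^2\frac{R_w(\partial_af)}{z-a}\biggr),
\qquad q=z(z-1)(z-2).
\end{equation}

Let $G$ be as in the statement, and let $Q\in A^*[z]$ be the polynomial part of $M(G,\cdot)$.
Put $w_0=(G,Q)$ and $w_{i+1}=q\nabla w_i$, and write $w_i=(G_i,Q_i)\in W[z]$.
The hypothesis says that $R_{w_0}=O(z^{-n-1})$. By \eqref{eq:remainder}, we obtain
\begin{equation}\label{eq:orders}
\deg G_i\le n-1+2i,\qquad R_{w_i}=O(z^{-n-1+2i}).
\end{equation}

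Let $d=\dim W$. For large $n$ we have $N_A(n-2d+1)>DN_B(n+2d)$.
Hence there is a non-zero $F\in A[z]$ of degree at most $n-2d$ which is orthogonal to all elements
of $C[z]$ of degree less than $n+2d$. If $P\in C^*[z]$ is the polynomial part of $M(\cdot,F)$, then
\begin{equation}\label{eq:dual}
M(\gamma,F)-P(\gamma)=O(z^{-n-2d-1})\qquad(\gamma\in C).
\end{equation}
For $i<d$, consider the polynomial
\[P(G_i)-Q_i(F)=R_{w_i}(F)-\bigl(M(G_i,F)-P(G_i)\bigr).\]
It is $O(z^{-1})$ by \eqref{eq:orders} and \eqref{eq:dual}, so it vanishes.
Thus the linear form $\ell(G',Q')=P(G')-Q'(F)$ vanishes on the $\K(z)$-span of $w_0,\ldots,w_{d-1}$.
This span is $\nabla$-stable. By \Cref{lem:constant}, it equals $S\otimes\K(z)$ for a subspace $S\subset W$
stable under $T_0,T_1,T_2$.

Suppose that $\pr(G)\ne 0$. Then $S$ contains an element $(\gamma,\alpha)$ with $\pr(\gamma)\ne 0$.
The map $\pr$ commutes with $\partial_0$ and $\partial_1$.
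After applying a suitable product of $T_0$ and $T_1$, we may therefore assume that
$\varepsilon(\pr(\gamma))\ne 0$. Since
\[T_2(\gamma,\alpha)=\bigl(0,\,-\varepsilon(\pr(\gamma))\,\varepsilon\bigr),\]
it follows that $(0,\varepsilon)\in S$.
The forms $\varepsilon\circ\partial_{a_1}\circ\cdots\circ\partial_{a_r}$ extract the coefficients of words,
so they span $A^*$. Hence $S$ contains $0\oplus A^*$.
The vanishing of $\ell$ on this subspace means that $F=0$, a contradiction.
\end{proof}

\section{The lower bound}

We prove the following statement, from which \Cref{thm:bound} will be deduced.

\begin{thm}\label{thm:field}
Let $\K\subset\Q_2$ be a number field of degree $e$. For every $k\ge 0$, the $\K$-span of $\cZ_{\le k}$ has
dimension at least
\[\frac{2^{k/3}}{8\,\bigl(e(k+2)\bigr)^{2/3}}.\]
\end{thm}

The proof compares the archimedean and $2$-adic sizes of a determinant of moments.
Such determinants were applied to irrationality by Zudilin \cite{Z}, and they appear in the recent works
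\cite{FLSZ,L} on single zeta values. The $2$-adic estimate below is the usual one for Laurent's
interpolation determinants.

\begin{prop}\label{prop:dichotomy}
In the notation of \S4, if $N_A>DN_B$, then
\[D\ge\frac{N_B}{8e(k+2)}.\]
\end{prop}
\begin{proof}
We let $n\to\infty$. The letter $c$ denotes positive constants independent of $n$.

Choose a basis $\xi_0=1,\xi_1,\ldots,\xi_{D-1}$ of $V$, with dual basis $\lambda_0,\ldots,\lambda_{D-1}$.
Let $f$ and $g$ run over fixed bases of $\cF_{\le k-j}$ and $\cF_{\le j}$.
Consider the matrix with entries
\[\lambda_\nu\bigl(m_{i+l}(g\shuffle f)\bigr)\qquad(0\le\nu<D,\ \ 0\le i,l<n),\]
whose rows are indexed by $(\nu,i,g)$ and whose columns are indexed by $(l,f)$.
There are $r=N_Bn$ rows with $\nu=0$.
By \Cref{prop:nonvanishing}, they are linearly independent modulo the span of the other rows.
Select these $r$ rows, together with a maximal independent set of rows with $\nu\ge 1$.
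Choosing suitable columns, we obtain a non-zero determinant $\Delta\in\K$ of size $\rho\le Dr$.

We first bound its height. Let $\delta_n$ be the least common multiple of $1,\ldots,2n$,
so that $\log\delta_n=2n+o(n)$. Apply $\lambda_\nu$ to \eqref{eq:moments} and use induction on the weight.
This shows that every conjugate of every entry has absolute value at most $c\,2^{2n}$.
It also shows that the entries become algebraic integers after multiplication by $b\,\delta_n^{k+1}$,
for a positive integer $b$ independent of $n$.
Thus $\Delta'=(b\,\delta_n^{k+1})^\rho\Delta$ is a non-zero algebraic integer, and
\begin{equation}\label{eq:arch}
\log|\mathrm{N}_{\K/\Q}(\Delta')|\le e\,Dr\,\bigl(2n(k+2)+o(n)\bigr).
\end{equation}

Next we bound it $2$-adically. To the row $(0,i,g)$, add the sum over $\nu\ge 1$ of $\xi_\nu$ times
the row $(\nu,i,g)$. The added vector lies in the $\Q_2$-span of the selected rows with $\nu\ge 1$,
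so $\Delta$ does not change. If we write $t^iL_g=\sum_{\mu\ge 0}\gamma_\mu t^\mu$,
the entries of the new row are
\[m_{i+l}(g\shuffle f)=\sum_{\mu\ge 0}\gamma_\mu v_\mu(l,f),\qquad
v_\mu(l,f)\coloneqq\int_2^0t^{\mu+l}L_f(t)\,dt.\]
Since $L_f$ and $L_g$ converge on the open unit disc, and since
$|2^\mu/\mu|_2\le c\,2^{-7\mu/8}$ for $\mu\ge 1$, we have
\[|\gamma_\mu|_2\le c\,2^{\mu/8},\qquad|v_\mu(l,f)|_2\le c\,2^{-7\mu/8}\]
uniformly in $i$ and $l$. Expand an $r\times r$ minor of the new rows by multilinearity.
Only terms with $r$ distinct values of $\mu$ survive, and the sum of these values is at least $r(r-1)/2$.
The minor therefore has absolute value at most $c^r\,2^{-3r(r-1)/8}$.
The remaining rows of $\Delta'$ have entries in $\Z_2$. By the Laplace expansion,
\begin{equation}\label{eq:2-adic}
|\Delta'|_2\le c^r\,2^{-3r(r-1)/8}.
\end{equation}

A non-zero algebraic integer of $\K\subset\Q_2$ satisfies
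$|\mathrm{N}_{\K/\Q}(\Delta')|\ge|\Delta'|_2^{-1}$.
Combine this with \eqref{eq:arch} and \eqref{eq:2-adic}, divide by $rn$, and let $n\to\infty$. We get
\[2eD(k+2)\ge\frac{3\log 2}{8}\,N_B.\]
As $3\log 2>2$, the proposition follows.
\end{proof}

\begin{proof}[Proof of \Cref{thm:field}]
Put $\tau=e(k+2)$. \Cref{prop:dichotomy} and \eqref{eq:size F} give, for every $0\le j\le k$,
\begin{equation}\label{eq:min}
D\ge\min\Bigl\{\frac{N_A}{N_B},\frac{N_B}{8\tau}\Bigr\}
\ge\min\Bigl\{\frac45\,2^{k-2j},\frac{2^j}{10\tau}\Bigr\}.
\end{equation}
Since $D\ge 1$, we may assume that $2^{k/3}>8\tau^{2/3}$. Let $j$ be the integer with
\[2^{1/3}(2^k\tau)^{1/3}<2^j\le 2^{4/3}(2^k\tau)^{1/3}.\]
Our assumption implies $0\le j\le k/2$. Both terms on the right of \eqref{eq:min} are then at least
$2^{k/3}\tau^{-2/3}/(5\cdot 2^{2/3})$, and $5\cdot 2^{2/3}<8$.
\end{proof}

\begin{proof}[Proof of \Cref{thm:bound}]
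For odd $m\ge 3$, the value $\zeta_2(m)$ is a non-zero rational multiple of the value at $m$ of the
Kubota--Leopoldt $2$-adic zeta function \cite{F1}.
That function does not vanish there: by the theorem of von Staudt--Clausen and continuity,
$m-1$ times its value has valuation $-1$.
Taking products of $\zeta_2(3)$ and $\zeta_2(5)$, we see that $\cZ_m\ne 0$ for all $m\ge 8$.

For $i\le k-8$, multiplication by a non-zero element of $\cZ_{k-i}$ embeds $\cZ_i$ into $\cZ_k$.
\Cref{thm:field} with $\K=\Q$ now yields
\[\dim\cZ_k\ge\frac{\dim\cZ_{\le k-8}}{k-7}\ge\frac{2^{(k-8)/3}}{8\,k^{5/3}},\]
and $8\cdot 2^{8/3}<51$.
\end{proof}

\begin{rem}
Suppose that all elements of $\cZ_{\le k}$ are algebraic, and let $\K$ be the field they generate.
Their $\K$-span is one-dimensional, so \Cref{thm:field} gives
\[[\K:\Q]\ge\frac{2^{k/2}}{23(k+2)}.\]
For large $k$, this exceeds the upper bound $a_0+\cdots+a_k$ for $\dim_\Q\cZ_{\le k}$.
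\end{rem}

\section{Relationship with the dimension conjecture}

The algebra $\cF$ was defined motivically, whereas holomorphy is an elementary property of $L_f$. Put
\[\Hol_k\coloneqq\{f\in\fh\text{ of weight }k\mid L_f\in\cO\},\]
so that $\cF_k\subset\Hol_k$.

\begin{prop}\label{prop:equivalence}
The equality $\dim_\Q\cZ_k=a_k$ holds for all $k$ if and only if $\Hol_k=\cF_k$ for all $k$.
\end{prop}
\begin{proof}
By \eqref{eq:Psi}, the derivative of $L_f$ with respect to $\log t$ is $\langle f,\Psi XG_0(t)\rangle$.
The coefficients of $G_0(t)$ are linearly independent over $\Q_2$, by the linear independence of iterated
integrals. Hence $L_f$ is holomorphic if and only if $\langle f,\Psi Xh\rangle=0$ for all $h$.
As in the proof of \Cref{prop:recursion}, we deduce that
\[\Hol_{k+1}=\Hol_k\,y\ \oplus\ \{f\in\Hol_k\mid L_f(0)=0\}\,x.\]
Suppose that $\Hol_k=\cF_k$, which is true for $k=0$. Then \Cref{thm:algebra} (3) gives
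\[\dim\Hol_{k+1}=2\dim\cF_k-\dim\cZ_k.\]
By \eqref{eq:dim}, $\Hol_{k+1}=\cF_{k+1}$ is equivalent to $\dim\cZ_k=a_k$.
Both implications follow by induction on $k$.
\end{proof}

Thus the $2$-adic dimension conjecture says that the series in \Cref{thm:algebra} (1) counts all holomorphic
hyperlogarithms based at $2$. In this form it involves only convergent series of multiple harmonic sums.

\end{document}
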